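\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{property}{Property}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}
\newcommand{\lead}[1]{\medskip\noindent\textbf{#1}}

\title{Improving the Diameter of Planar Graphs\\ in Single-Exponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\textsc{Planar Diameter Improvement} asks whether edges can be added to an $n$-vertex graph so that the result is planar and has diameter at most $d$. The problem has been known to be fixed-parameter tractable since 1993, but by a non-constructive argument. We give an explicit deterministic algorithm that runs in $2^{d^{O(1)}}n$ time. Even for inputs with a prescribed embedding, the best published bound is $2^{d^{O(d)}}n^{O(d)}$. The algorithm is a dynamic program over sketches of embedded partial solutions. Its single-exponential dependence on $d$ comes from a new structural theorem: every planar graph of diameter at most $d$ has a set of $d^{O(1)}$ hubs such that any two vertices are joined by a walk of length at most $d$ through a hub.
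\end{abstract}

\section{Introduction}

The diameter is one of the most basic measures of a network, and adding links is the most direct way to improve it. In 1993, Dejter and Fellows~\cite{DF93} asked how far this can be taken if the network must stay planar. A \emph{completion} of a graph $G$ is a planar supergraph of $G$ on the same vertex set. In \textsc{Planar Diameter Improvement} we are given $G$ and an integer $d$, and we must decide whether $G$ has a completion of diameter at most $d$. If it does, we call $(G,d)$ \emph{positive}. The number of new edges is unlimited and no embedding is prescribed.

The problem is a standard example of non-constructive tractability~\cite{DF99}. For each $d$ the positive instances are closed under minors, so they can be recognized in polynomial time by the theory of Robertson and Seymour~\cite{RS13,RS20}. This argument supplies neither the algorithm nor its dependence on $d$. Self-reduction~\cite{FL89} gives one algorithm for all $d$, but no computable bound on its running time. Finding a constructive fixed-parameter algorithm is a long-standing question, raised again in~\cite{GRT15,Oli21} and listed as Open Problem~5.1 in the survey~\cite{CDFG23}.

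Explicit algorithms have been published for several variants. Cohen et al.~\cite{CGK17} solved the outerplanar analogue in polynomial time. Golovach, Requil\'e and Thilikos~\cite{GRT15} treated embedded inputs with at most $k$ new edges per face, in time doubly exponential in $\poly(k,d)$. Lokshtanov, de Oliveira Oliveira and Saurabh~\cite{LOS18} solved the embedded variant without this restriction in $2^{d^{O(d)}}n^{O(d)}$ time. For connected graphs of maximum degree $\Delta$, de Oliveira Oliveira~\cite{Oli21} obtained time $f(d)\,2^{O(\Delta d)}n^{O(d)}$ with $f$ computable. A computable dependence on $d$ also appears to be obtainable from a general theorem of Courcelle and S\'enizergues~\cite{CS98} on obstruction sets, although that route gives no explicit bound.

\lead{Our contribution.} We give an explicit algorithm that is linear in $n$ and has only one exponential in $d$.

\begin{theorem}\label{th:main}
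Given an $n$-vertex graph $G$ and an integer $d$, one can decide deterministically in $2^{d^{O(1)}}n$ time whether $G$ has a completion of diameter at most $d$.
\end{theorem}

In particular, the problem is polynomial for $d\le(\log n)^c$, for some constant $c>0$. A completion can be found with $O(n^2)$ calls, by adding each missing edge that keeps the instance positive. For $3$-connected graphs the embedding is unique, so there Theorem~\ref{th:main} also improves both factors of the bound in~\cite{LOS18}.

The running time is governed by the number of vertices needed to certify the diameter. A \emph{hub set} of a graph of diameter at most $d$ is a vertex set $S$ such that for all vertices $u,v$, possibly equal, some $s\in S$ satisfies $\dist(u,s)+\dist(s,v)\le d$.

\begin{theorem}\label{th:hubs}
For $d\ge2$, every planar graph of diameter at most $d$ has a hub set of size $d^{O(1)}$.
\end{theorem}

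For the pairs with $u=v$ and even $d$, a constant number of hubs suffices by a theorem of Chepoi, Estellon and Vax\`es~\cite{CEV07}. We borrow from them, and from~\cite{BT15}, the use of VC-dimension. For general pairs, the usual greedy arguments lead to half graphs in the $d$-th power, and these can be exponentially large in planar graphs~\cite{Sok21}. The closest result we know is the polynomial bound of Kluk et al.~\cite{KLN26} on comatchings in planar metrics, which suggested that a polynomial bound might hold here. We do not use it. In a comatching the designated pairs are far apart, whereas ours are close, and their shortest paths create further cases.

\lead{Proof strategy.} We start from the method by which Angelini et al.~\cite{ABD22} recognize map graphs of bounded treewidth; see also~\cite{DLM22}. They build an unknown embedded witness along a tree-decomposition of the input. Of each partial witness they keep only a \emph{sketch}, in which the face boundaries are shortcut to a few anchor vertices, and they discard redundant parallel parts by re-embedding the witness.

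Our witness is the completion. Its edges need not respect the decomposition of the input, so the number of anchors is not bounded a priori. Theorem~\ref{th:hubs} reduces the task to controlling the distances to $d^{O(1)}$ sources. We then show that, as seen from all but $d^{O(1)}$ places, these sources behave like two. This lets us delete redundant parallel parts of the input. It also lets us redraw the new edges so that $d^{O(1)}$ anchors suffice at every node. Aligning an unknown solution with a given decomposition is an idea from~\cite{BK96,BP22}, and certifying embeddings by counting faces along a decomposition follows~\cite{Gro14,KP19}.

\lead{Paper structure.} Section~\ref{se:prelim} fixes notation and tools. Section~\ref{se:hubs} proves Theorem~\ref{th:hubs}. Section~\ref{se:basic} shows how to simplify inputs and completions. Section~\ref{se:sketches} defines sketches, and Section~\ref{se:algorithm} gives the algorithm. Section~\ref{se:conclusions} lists open problems.

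\section{Preliminaries}\label{se:prelim}

Graphs are simple unless called multigraphs. We assume $d\ge2$ and that $G$ has at least three vertices, as the other cases are trivial. The notation $\poly(\cdot)$ stands for a fixed polynomial, which may differ between occurrences. For a vertex set $D$, we write $N(D)$ for the set of vertices outside $D$ that have a neighbor in $D$.

\lead{Distances.} A \emph{geodesic} is a shortest path. The \emph{profile} of a vertex on a set or tuple $Z$ of vertices is the vector of its distances to the members of $Z$. Vectors are compared coordinatewise. The first property below follows from the triangle inequality.

\begin{property}\label{pr:swap}
(a) If a geodesic from $w$ to $s$ meets a geodesic from $w'$ to $s'$, then $\dist(w,s')+\dist(w',s)\le\dist(w,s)+\dist(w',s')$.

(b) If $c$ lies on a geodesic from $w$ to $s$ and $\dist(w',s)=\dist(w,s)$, then $\dist(w,c)\le\dist(w',c)$.
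\end{property}

\begin{property}[\cite{JR24}]\label{pr:profiles}
The vertices of a planar graph of diameter at most $d$ have at most $(d+1)^4|Z|^4$ distinct profiles on a non-empty vertex set $Z$.
\end{property}

\lead{Embeddings.} Each edge consists of two \emph{darts}, one at each end, and $\alpha$ denotes the map that exchanges them. A \emph{rotation system} is a cyclic order of the darts at each vertex. If $\sigma$ is its successor map, its \emph{faces} are the cycles of $\sigma\circ\alpha$. For a connected multigraph with at least one edge, $|V|-|E|+\#\text{faces}\le2$, and equality holds exactly for the planar embeddings. A \emph{corner} is the angle between a dart and its successor. Each face of a connected plane graph is the interior of a polygon, in which a vertex may occur at several corners.

Every continuous map of $K_{3,3}$ to the plane sends two disjoint edges to intersecting curves~\cite{vK32,Tut70}. We use this in the following form.

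\begin{property}\label{pr:k33}
Map the vertices of $K_{3,3}$ to vertices of a planar graph, and its edges to walks between the images of their ends. Then two disjoint edges are mapped to walks that share a vertex.
\end{property}

A graph is \emph{$\tau$-cohesive} if deleting any vertex set $X$ leaves at most $\tau(|X|+1)$ components. Adding edges preserves this property. Let $A$ be a vertex set of a plane graph $H$. A \emph{bridge} of $A$ is either one edge with both ends in $A$, or the set of edges incident with one component of $H-A$. A corner is \emph{critical} for $A$ if its two darts belong to different bridges.

\begin{lemma}\label{le:corners}
A $\tau$-cohesive plane graph has $\poly(\tau,|A|)$ corners that are critical for $A$.
\end{lemma}
\begin{proof}
There are $b\le\tau(|A|+1)+3|A|$ bridges, and every critical corner is at a vertex $x\in A$. Two bridges $B,B'$ cannot occur around $x$ in the order $B,B',B,B'$, since this would give two cycles that cross at $x$ and meet nowhere else. A sequence over $b$ symbols without such an alternation has at most $2b-1$ maximal runs. So there are at most $2b|A|$ critical corners.
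\end{proof}

\lead{Tree-decompositions.} A planar graph of diameter at most $d$ has treewidth at most $3d+1$~\cite{RS3}. We also use a standard fact about graphs of treewidth $t$ with non-negative vertex weights of total $1$: for each integer $M\ge1$, one can delete at most $M(t+1)$ vertices so that every remaining component has weight at most $1/M$.

An \emph{elimination forest} of $G$ is a rooted forest on $V(G)$ in which every edge of $G$ joins a vertex to one of its ancestors. The \emph{subtree} $T_v$ consists of $v$ and its descendants. The \emph{width} of the forest is $\max_v|N(T_v)|$. It has \emph{branching} at most $\Delta$ if it has at most $\Delta$ roots and no vertex has more than $\Delta$ children. It is \emph{connected} if every $G[T_v]$ is connected, in which case every non-root vertex $v$ has its parent in $N(T_v)$. A tree-decomposition of width $t$ gives an elimination ordering of width $t$. The elimination tree of that ordering~\cite{Liu90} is a connected elimination forest of width at most $t$, and it can be computed in $\poly(t)\,n$ time.

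\begin{lemma}\label{le:cohesive}
A graph with a connected elimination forest of width at most $t$ and branching at most $\Delta$ is $(t+\Delta)$-cohesive.
\end{lemma}
\begin{proof}
Let $K$ be a component of $G-X$ and let $a$ be its highest vertex, so $K\subseteq T_a$. If $K=T_a$, then $a$ is a root or a child of a vertex of $X$. This accounts for at most $\Delta(|X|+1)$ components. Otherwise $K$ has a neighbor $x\in X\cap T_a$. The connected set $K\cup\{x\}$ contains $x\in T_x$ and $a\notin T_x$, so $K$ meets $N(T_x)$. This accounts for at most $t|X|$ components.
\end{proof}

\section{Hubs of Planar Graphs}\label{se:hubs}

Throughout this section, $H$ is a planar graph of diameter at most $d$. A \emph{pair} is an ordered pair $(u,v)$ of vertices, possibly equal. A vertex $c$ \emph{serves} $(u,v)$ if $\dist(u,c)+\dist(c,v)\le d$. In particular, every vertex of a geodesic from $u$ to $v$ serves $(u,v)$.

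\begin{definition}
A \emph{class} on a vertex set $Z$ is a non-empty set $K$ of pairs, none served by a vertex of $Z$, whose first vertices all have the same profile on $Z$ and whose second vertices all have the same profile on $Z$. For $z\in Z$ we put $\delta_K(z)=\dist(u,z)-\dist(v,z)$, where $(u,v)\in K$. Two classes on $Z$ are \emph{separated} if no component of $H-Z$ contains vertices of pairs from both.
\end{definition}

\begin{lemma}\label{le:delta}
(a) Let $K$ be a class on $Z$, let $(u,v),(u',v')\in K$, and let $a,b\in Z$ satisfy $\delta_K(a)<\delta_K(b)$. Then every geodesic from $u$ to $a$ is disjoint from every geodesic from $v'$ to $b$.

(b) Let $L,R$ be separated classes on $Z$. Then some $z\in Z$ satisfies $\delta_L(z)<\delta_R(z)$ and $\dist(u,z)+\dist(z,v')\le d$ for all $(u,v)\in L$ and $(u',v')\in R$.
\end{lemma}
\begin{proof}
(a) If the geodesics meet, then Property~\ref{pr:swap}(a) rearranges to $\delta_K(b)\le\delta_K(a)$.

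(b) Choose one pair from each class. A geodesic from $u$ to $v'$ contains a vertex $z\in Z$, and $\dist(u,z)+\dist(z,v')\le d$. This inequality depends only on the profiles, so it holds for all choices. Since $z$ serves neither pair, $\dist(v,z)>\dist(v',z)$ and $\dist(u',z)>\dist(u,z)$. Hence $\delta_L(z)<\delta_R(z)$.
\end{proof}

A probability distribution on pairs is \emph{$\varepsilon$-spread} if, for each vertex, the pairs it serves have total probability at most $\varepsilon$. Conditioning such a distribution on an event of probability at least $1/q$ gives a $q\varepsilon$-spread distribution.

\begin{lemma}\label{le:classes}
Let $r\ge2$ and $Y\subseteq V(H)$. There is $q=\poly(d,r,|Y|)$ such that, for every $(1/q)$-spread distribution, there are a connected set $Z\supseteq Y$ with $|Z|\le q$ and $r$ pairwise separated classes on $Z$, each of probability at least $1/q$.
\end{lemma}
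\begin{proof}
Weight each vertex by its probability of being the first vertex of the pair. Choose at most $4r(3d+2)$ vertices whose removal leaves components of weight at most $1/(4r)$. Add $Y$, and then add geodesics from all these vertices to one fixed vertex. The resulting set $Z$ is connected and has size at most $\zeta=(4r(3d+2)+|Y|)(d+1)$. Put $q=4r((d+1)\zeta)^8$.

The pairs served by no vertex of $Z$ have probability at least $1-\zeta/q\ge1/2$. Each of them has both vertices in one component of $H-Z$, and each component carries probability at most $1/(4r)$. We can therefore greedily form $r$ disjoint groups of components, each carrying such pairs of probability between $1/(4r)$ and $1/(2r)$. By Property~\ref{pr:profiles}, the pairs of a group split into at most $((d+1)\zeta)^8$ classes. Take the most likely class of each group.
\end{proof}

The next lemma is the main step.

\begin{lemma}\label{le:spread}
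There is $\varepsilon=1/\poly(d)$ such that no distribution on the pairs of $H$ is $\varepsilon$-spread.
\end{lemma}
\begin{proof}
Suppose that $\mu$ is $\varepsilon$-spread. We apply Lemma~\ref{le:classes} twice and then use one union bound. Each of these steps is valid once $\varepsilon$ is a sufficiently small inverse polynomial in $d$.

\emph{First round.} Lemma~\ref{le:classes} with $r=2$ and $Y=\emptyset$ gives a connected set $Z$ and two separated classes on it. By Lemma~\ref{le:delta}(b), applied in both directions, the difference of their two $\delta$-functions takes both signs on $Z$. So one of the classes, call it $K$, has a non-constant $\delta$-function. Choose $x,y\in Z$ with $\delta_K(x)<\delta_K(y)$.

\emph{Second round.} Apply Lemma~\ref{le:classes} to $\mu$ conditioned on $K$, with $r=(2d+1)^2+1$ and $Y=Z$. We obtain a set $Z'\supseteq Z$ and $r$ pairwise separated classes on $Z'$, which we may take to be subsets of $K$. Each has $\mu$-probability at least $1/\poly(d)$. All values of $\delta$ lie in $\{-d,\dots,d\}$. Hence two of these classes, $L$ and $R$, have the same minimum $\delta^-$ and the same maximum $\delta^+$ of $\delta$ over $Z'$. For $C\in\{L,R\}$, choose $a_C^-,a_C^+\in Z'$ at which $\delta_C$ attains these values. By Lemma~\ref{le:delta}(b), there are $z,z'\in Z'$ such that $\delta_L(z)<\delta_R(z)$, $\delta_R(z')<\delta_L(z')$, and
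\[
\dist(u,z)+\dist(z,v')\le d,\qquad \dist(u',z')+\dist(z',v)\le d
\]
for all $(u,v)\in L$ and $(u',v')\in R$.

Call $x,z$ the \emph{exits} of $L$ and $y,z'$ its \emph{entries}. Call $x,z'$ the exits of $R$ and $y,z$ its entries. The two classes share their extreme values, and both agree with $K$ on $x$ and $y$. So for $C\in\{L,R\}$,
\begin{equation}\label{eq:exit}
\delta_C(o)<\delta^+\ \text{ for each exit $o$ of $C$},\qquad
\delta_C(e)>\delta^-\ \text{ for each entry $e$ of $C$}.
\end{equation}

\emph{Sampling.} Fix one geodesic between every two vertices. The \emph{web} of a pair $(u,v)$ is the union of the fixed geodesic from $u$ to $v$ and the fixed geodesics from $u$ and from $v$ to $x,y,z,z',a_L^\pm,a_R^\pm$. It has at most $17(d+1)$ vertices. Independently draw five \emph{samples} from $\mu$ conditioned on $L$ and five from $\mu$ conditioned on $R$. The probability that a vertex in the web of one sample serves another sample is at most $90\cdot17(d+1)\,\varepsilon/\min\{\mu(L),\mu(R)\}<1$. We may therefore fix the samples so that
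\begin{equation}\label{eq:indep}
\text{no vertex in the web of a sample serves another sample.}
\end{equation}

A sample $(u,v)$ is \emph{tangled} if it is served by a vertex that lies both on the fixed geodesic from $u$ to an exit of its class and on the fixed geodesic from $v$ to an entry of its class.

\begin{claim}\label{cl:tangled}
Of any two samples $p=(u,v)\in L$ and $p'=(u',v')\in R$, at least one is tangled.
\end{claim}

Consider $K_{3,3}$ with sides $\{u,u',y\}$ and $\{v,v',x\}$. Map the edges $ux$, $u'x$, $yv$, $yv'$, $uv$, $u'v'$ to the fixed geodesics, and map $yx$ to a path in $H[Z]$. Map $uv'$ to the walk formed by the fixed geodesics from $u$ to $z$ and from $z$ to $v'$. Map $u'v$ to the analogous walk through $z'$. These last two walks have length at most $d$. By Property~\ref{pr:k33}, the images of two disjoint edges share a vertex $c$. Up to exchanging the roles of $p$ and $p'$, there are six cases.
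\begin{enumerate}
\item The edge $yx$ and one of $uv,u'v',uv',u'v$. Both pairs belong to the class $K$ on $Z$, so $c\in Z$ serves them. This is impossible.
\item One of $ux,u'x$ and one of $yv,yv'$. This contradicts Lemma~\ref{le:delta}(a) for $K$.
\item The edge $uv$ and one of $u'x,yv',u'v'$. Then $c$ serves $p$ and lies in the web of $p'$, contrary to~\eqref{eq:indep}.
\item The edges $uv'$ and $u'x$. Property~\ref{pr:swap}(b) gives $\dist(u',c)\le\dist(u,c)$, so $c$ serves $p'$. By~\eqref{eq:indep}, $c$ is not on the geodesic from $u$ to $z$, so it is on the one from $z$ to $v'$. Thus $p'$ is tangled.
\item The edges $uv'$ and $yv$. Property~\ref{pr:swap}(b) gives $\dist(v,c)\le\dist(v',c)$, so $c$ serves $p$. By~\eqref{eq:indep}, $c$ is on the geodesic from $u$ to $z$. Thus $p$ is tangled.
\item The edges $uv'$ and $u'v$. The four distances from $c$ to $u,v,u',v'$ sum to at most $2d$, so $c$ serves one of the pairs, say $p$. By~\eqref{eq:indep}, $c$ is on the geodesics from $u$ to $z$ and from $v$ to $z'$. Thus $p$ is tangled.
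\end{enumerate}
This proves Claim~\ref{cl:tangled}.

\emph{A forbidden minor.} By the claim, all five samples of some class $C\in\{L,R\}$ are tangled. Three of them, $(u_j,v_j)$ for $j=1,2,3$, are tangled with the same exit $o$. Let $c_j$ be the serving vertex and $e_j$ the entry in the definition. Define three connected subgraphs, using the fixed geodesics:
\begin{itemize}
\item $T^-$ is the union of the geodesics from the $u_j$ to $a_C^-$;
\item $T^+$ is the union of the geodesics from the $v_j$ to $a_C^+$;
\item $T^0$ is the union of the segments from $c_j$ to $o$ of the geodesics from the $u_j$ to $o$.
\end{itemize}
Since $\delta^-<\delta^+$ and $\delta_C(o)<\delta^+$, Lemma~\ref{le:delta}(a) shows that $T^+$ is disjoint from $T^-$ and from $T^0$. Suppose that a vertex $w$ lies on the segment from $c_j$ to $o$ and on the geodesic from $u_i$ to $a_C^-$. Property~\ref{pr:swap}(b) gives $\dist(u_j,w)\le\dist(u_i,w)$, and therefore
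\[
\dist(u_j,c_j)+\dist(c_j,w)+\dist(w,a_C^-)\le\dist(u_i,a_C^-)=\dist(u_j,a_C^-).
\]
So $c_j$ lies on a geodesic from $u_j$ to $a_C^-$. It also lies on a geodesic from $v_j$ to $e_j$. As $\delta^-<\delta_C(e_j)$ by~\eqref{eq:exit}, this contradicts Lemma~\ref{le:delta}(a). Hence $T^-,T^0,T^+$ are pairwise disjoint.

Let $B_j$ be the union of the segment from $u_j$ to $c_j$ of the geodesic to $o$ and the segment from $v_j$ to $c_j$ of the geodesic to $e_j$. This set is connected and lies in the web of the $j$-th sample, and all its vertices serve that sample. By~\eqref{eq:indep}, it avoids the webs of the other two samples. It also avoids $Z'$. Each of the nine paths that form $T^-,T^0,T^+$ starts in its own set $B_j$; keep only the part after its last vertex in $B_j$. The three trimmed subgraphs remain connected, since all kept parts end at $a_C^-$, $o$ or $a_C^+$. They avoid $B_1,B_2,B_3$ and are adjacent to each of them. This is a $K_{3,3}$-minor of $H$, a contradiction.
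\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:hubs}]
By Lemma~\ref{le:spread} and the minimax theorem, there is a probability distribution on the vertices under which, for every pair, the set of vertices serving it has probability at least $\varepsilon=1/\poly(d)$. The trace of this set on a vertex set $A$ is determined by two profiles on $A$. By Property~\ref{pr:profiles}, the VC-dimension $\nu$ of the family of these sets satisfies $2^\nu\le((d+1)\nu)^8$, so $\nu=O(\log d)$. By the $\varepsilon$-net theorem~\cite{HW87}, some set of $O((\nu/\varepsilon)\log(\nu/\varepsilon))$ vertices meets every member of the family that has probability at least $\varepsilon$. This is a hub set.
\end{proof}

\section{Basic Properties of Completions}\label{se:basic}

We first replace the diameter by distances to a few vertices.

\begin{definition}
Let $\Pi\subseteq\{0,\dots,d+1\}^k$. A \emph{$\Pi$-completion} of $G$ is a completion together with a tuple of $k$ \emph{sources}, not necessarily distinct, such that the profile of every vertex on the sources is at most some member of $\Pi$.
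\end{definition}

\begin{lemma}\label{le:reduce}
There are $k=\poly(d)$ and a family of sets $\Pi\subseteq\{0,\dots,d\}^k$, computable in $2^{\poly(d)}$ time, such that $(G,d)$ is positive if and only if $G$ has a $\Pi$-completion for some $\Pi$ in the family.
\end{lemma}
\begin{proof}
Let $k$ be the bound of Theorem~\ref{th:hubs}. Take all sets $\Pi$ of at most $(d+1)^4k^4$ vectors such that any $\pi,\pi'\in\Pi$, possibly equal, satisfy $\pi_i+\pi'_i\le d$ for some $i$. Every such $\Pi$-completion has diameter at most $d$. Conversely, given a completion of diameter at most $d$, use a hub set as sources, with repetitions if needed. By Property~\ref{pr:profiles}, the set of its profiles belongs to the family.
\end{proof}

\lead{Tridents.} Let $H$ be a planar graph with a set $S$ of at most $k$ sources, such that every vertex is within distance $d+1$ of every source. Let $R$ be a non-empty vertex set. For $s\in S$, put $m_s=\min_{w\in R}\dist(w,s)$. A vertex $w\in R$ \emph{offers} $s$ if $\dist(w,s)=m_s$, and the sources it offers form its \emph{offer set}. A \emph{descent} for $R$ is a path of length $m_s$ that ends at a source $s$.

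\begin{property}\label{pr:descent}
A descent for $R$ has no edge with both ends in $R$. If $R=N(D)$ and $D$ contains no source, then every descent for $R$ avoids $D$.
\end{property}

Indeed, every vertex of a descent to $s$ is within distance $m_s$ of $s$, and all but the first are closer. The vertices of $D$ are at distance more than $m_s$ from $s$.

A \emph{trident} of $R$ consists of vertices $w_1,w_2,w_3\in R$ and sources $s_1,s_2,s_3$ such that each $w_i$ offers $s_i$ and, for all $i\ne j$, either $w_i$ does not offer $s_j$ or $w_j$ does not offer $s_i$.

\begin{lemma}\label{le:few}
There is $\kappa=\poly(k,d)$ with the following property. Among any $\kappa+1$ vertex sets with tridents there are three for which $H$ has three disjoint connected subgraphs, each meeting all three sets and each a union of paths that are descents for all three sets.
\end{lemma}
\begin{proof}
The \emph{pattern} of a trident consists of its three sources and the nine distances $\dist(w_i,s_j)$. Put $\kappa=2k^3(d+2)^9$. Then three of the sets have tridents with the same pattern. In particular they have the same values $m_{s_i}$. Let $Z_i$ be the union of three geodesics to $s_i$, one from the vertex $w_i$ of each trident. Suppose that a geodesic of $Z_i$ meets one of $Z_j$, where $i\ne j$. Since the patterns agree, Property~\ref{pr:swap}(a) gives $\dist(w_i,s_j)+\dist(w_j,s_i)\le m_{s_i}+m_{s_j}$. Then $w_i$ offers $s_j$ and $w_j$ offers $s_i$, a contradiction.
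\end{proof}

\begin{lemma}\label{le:bipolar}
If $R$ has no trident, then one of the following holds.
\begin{itemize}
\item $R$ is \emph{unipolar}: some vertex of $R$ offers all sources.
\item $R$ is \emph{bipolar}: there are exactly two non-empty offer sets $O_1,O_2$, and $O_1\cup O_2=S$. Moreover, if $M_i$ is the set of vertices with offer set $O_i$, then there are disjoint connected subgraphs $Z_1\supseteq M_1$ and $Z_2\supseteq M_2$ that are unions of descents.
\end{itemize}
\end{lemma}
\begin{proof}
Every source is offered. So if there is only one inclusion-maximal offer set, then $R$ is unipolar. Three maximal sets $O_1,O_2,O_3$ would give a trident with $s_1\in O_1\setminus O_2$, $s_2\in O_2\setminus O_3$ and $s_3\in O_3\setminus O_1$. Suppose then that there are exactly two, $O_1$ and $O_2$. A further non-empty offer set, say $O_3\subsetneq O_1$, would give a trident with $s_1\in O_1\setminus O_3$, $s_2\in O_2\setminus O_1$ and $s_3\in O_3$. Finally, choose $s_1\in O_1\setminus O_2$ and $s_2\in O_2\setminus O_1$, and let $Z_i$ be a union of geodesics from the vertices of $M_i$ to $s_i$. These subgraphs are disjoint by Property~\ref{pr:swap}(a).
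\end{proof}

\lead{Redundant pieces.} A \emph{piece} of $G$ is a connected vertex set $D$ with $|N(D)|\le2$. If $|N(D)|=2$, write $N(D)=\{x,y\}$, with $x$ first in a fixed order of $V(G)$. If $|N(D)|=1$, write $N(D)=\{x\}$ and let $y$ be a new vertex. Otherwise let both $x$ and $y$ be new. Let $G_D$ be the graph on $D\cup\{x,y\}$ formed by the edge $xy$ and the edges of $G$ with an end in $D$.

Let $\Omega=\{(i,j)\in\{0,\dots,d+1\}^2:|i-j|\le1\}$. The \emph{signature} of $D$ is the family of down-closed sets $\Lambda\subseteq\Omega$ for which $G_D$ has a $\Lambda$-completion with sources $(x,y)$.

There are only $O(d)$ down-closed sets and $O(d)$ signatures. To see this, note that at most two elements of $\Omega$ have the same coordinate sum, and elements with different sums are comparable. So there are at most three down-closed sets with a given largest sum, and down-closed sets with different largest sums are nested. A signature is closed under passing to larger sets, so it is determined by its members with the smallest largest sum.

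\begin{lemma}\label{le:prune}
There is $m=\poly(d)$ with the following property. If $D_0,\dots,D_m$ are distinct pieces of $G$ with the same neighborhood $N$ and the same signature, then $(G,d)$ is positive if and only if $(G-D_0,d)$ is positive.
\end{lemma}
\begin{proof}
The pieces are distinct components of $G-N$. If $(G,d)$ is positive, take a completion of diameter at most $d$ and contract $D_0$ into a neighbor. No distance increases, so $(G-D_0,d)$ is positive.

Conversely, let $H$ be a completion of $G-D_0$ of diameter at most $d$. Let $S$ consist of $N$ and a hub set given by Theorem~\ref{th:hubs}, and put $k=|S|$. Let $Y$ be a union of geodesics from one source to all sources. At most $k(d+1)$ of the pieces meet $Y$. Among the others, at most $\kappa$ have a trident in their neighborhood in $H$. Otherwise, Lemma~\ref{le:few} and Property~\ref{pr:descent} would give three disjoint connected subgraphs that avoid three pieces and are adjacent to each of them, which is a $K_{3,3}$-minor. So for $m>k(d+1)+\kappa$ there is a piece $D$ among $D_1,\dots,D_m$ that avoids $Y$ and for which $R=N_H(D)$ has no trident.

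Let $Q$ be the component of $H-D$ that contains $Y$. It contains all descents for $R$. Each vertex of $N$ lies in $R$, is a source, and is the only vertex that offers itself. We build a completion $J$ of $G_D$. First contract each component of $H-D$ other than $Q$ into one of its neighbors in $D$. Then proceed according to Lemma~\ref{le:bipolar}.
\begin{itemize}
\item If $R$ is unipolar, let $x\in R$ offer all sources. Then $N\subseteq\{x\}$. Contract $Q$ into $x$, and add a pendant neighbor $y$ to $x$.
\item If $R$ is bipolar, then each vertex of $N$ forms one of the sets $M_1,M_2$ on its own. After exchanging these sets if necessary, choose $x\in M_1$ and $y\in M_2$ in agreement with the names given to the vertices of $N$. Extend $Z_1,Z_2$ to a partition of $Q$ into two connected sets, and contract these into $x$ and $y$. Since $Q$ is connected, $x$ and $y$ become adjacent.
\end{itemize}
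We claim that for every $u\in D$ and $s\in S$ there is $w\in\{x,y\}$, with $w=x$ in the unipolar case, such that
\begin{equation}\label{eq:hang}
\dist_J(u,w)+\dist_H(w,s)\le\dist_H(u,s).
\end{equation}
Take a geodesic of $H$ from $u$ to $s$. Let $w'$ be the successor of its last vertex in $D$, and put $\ell=\dist_H(u,w')$. Then $w'\in R\cap Q$, and in $J$ the vertex $u$ is within distance $\ell$ of the image of $w'$. In the unipolar case this gives~\eqref{eq:hang}. In the bipolar case, if $w'$ offers $s$ then so does its image, and we take that image as $w$. Otherwise $\dist_H(u,s)\ge\ell+m_s+1$. In $J$, both $x$ and $y$ are within distance $\ell+1$ of $u$, and one of them offers $s$. This proves~\eqref{eq:hang}.

Let $\Lambda\subseteq\Omega$ be the down-closure of the profiles in $J$ of the vertices of $D$ on $(x,y)$. Then $\Lambda$ belongs to the signature of $D$, so $G_{D_0}$ has a $\Lambda$-completion $J_0$ with sources $(x,y)$. Let $H'$ be obtained from $H$ by contracting $D$ into $x$. In the bipolar case $xy$ is an edge of $H'$. In the unipolar case, let $y$ now denote any neighbor of $x$ in $H'$. Glue $J$ and $J_0$ to $H'$ along the edge $xy$. The result is a completion of $G$.

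No vertex of $H'$ has moved farther from any source, and by~\eqref{eq:hang} neither has any vertex of $D$. The profile on $(x,y)$ of each vertex of $D_0$ is at most that of some vertex of $D$ in $J$. Thus every profile on $S$ in the new graph is at most some profile on $S$ in $H$. Since $S$ is a hub set of $H$, the new graph has diameter at most $d$.
\end{proof}

\lead{Aligned completions.} We now show that one completion can be made compatible with all small separations of a cohesive graph at once.

\begin{lemma}\label{le:align}
Let $G$ be $\tau$-cohesive and let $\Pi\subseteq\{0,\dots,d+1\}^k$. If $G$ has a $\Pi$-completion, then it has one, $H$, with the same sources and the following property. For every $X\subseteq V(G)$ and every union $C$ of components of $G-X$, the edges of $H$ between $C$ and $V(G)\setminus(C\cup X)$ have a vertex cover of size $\poly(k,d,\tau,|X|)$.
\end{lemma}
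\begin{proof}
Let $H_0$ be a $\Pi$-completion. We may assume that it is a plane triangulation. Offers refer to distances in $H_0$.

\emph{Keeping few edges.} Add fewer than $\tau$ edges of $H_0$ to $G$ to make it connected. The duals of the remaining edges form a forest on the triangles of $H_0$. Call a connected subgraph of this forest \emph{bad} if the set of vertices of its triangles has a trident.

There are at most $\kappa$ pairwise disjoint bad subgraphs. Otherwise, take three of them and the subgraphs $Z_1,Z_2,Z_3$ given by Lemma~\ref{le:few}. Each of the three covers an open connected region, formed by its triangles and by the edges dual to its own edges. By Property~\ref{pr:descent}, no $Z_i$ enters these regions. A new vertex in each region can be joined without crossings to all of $Z_1,Z_2,Z_3$, which gives a planar graph with a $K_{3,3}$-minor.

For connected subgraphs of a forest, the packing number equals the hitting number. So some set of at most $\kappa$ triangles meets every bad subgraph. Add the sides of these triangles too. Let $F$ be the set of all added edges and put $G_1=G+F$, so $|F|\le\tau+3\kappa$. Each face of $G_1$ is one of the chosen triangles or has a vertex set without tridents. In each face $f$ of the second kind, we delete the edges of $H_0$, called the \emph{old chords}, and draw new chords.

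\emph{Redrawing a face.} If the vertex set of $f$ is unipolar, choose a corner whose vertex offers all sources, call it a \emph{center}, and join it to all other corners.

Suppose that the vertex set is bipolar. A corner has \emph{type $i$} if its vertex is in $M_i$, and is \emph{neutral} otherwise. The disjoint connected subgraphs $Z_1,Z_2$ avoid $f$ by Property~\ref{pr:descent}. Hence no four corners have types $1,2,1,2$ in cyclic order. The typed corners therefore appear as $a_1,\dots,a_p,b_1,\dots,b_q$, with the $a_i$ of type~$1$ and the $b_j$ of type~$2$. Call $a_1$ and $b_1$ the \emph{centers}. Join $b_1$ to every $a_i$ and $a_1$ to every $b_j$. These chords do not cross.

A \emph{pocket} is a boundary arc between two consecutive typed corners $c,c'$. Let $u_1,\dots,u_r$ be its neutral corners, in order from $c$ to $c'$. Let $c$ have type $i$, and let $j$ be the other type. If no $u_l$ had an old chord to a corner of type $j$, join $c$ to all of $u_1,\dots,u_r$. Otherwise let $u_g$ and $u_h$ be the first and the last that had one, and join $c$ to $u_1,\dots,u_g$. We then distinguish two cases.
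\begin{itemize}
\item If $c'$ has type $j$, join $c'$ to $u_g,\dots,u_r$. No $u_l$ with $l>g$ had an old chord to a corner of type $i$, since it would cross the old chord from $u_g$ to type $j$.
\item If $c'$ has type $i$, then the center of type $j$ is joined to both $c$ and $c'$. Join this center to $u_g,\dots,u_h$, and join $c'$ to $u_h,\dots,u_r$. No $u_l$ with $g<l<h$ had an old chord to a corner of type $i$, since it would cross the old chord from $u_g$ or from $u_h$ to type $j$.
\end{itemize}
The new chords do not cross, and they have two properties.
\begin{enumerate}
\item[(A)] Every corner is within two chords of a corner of each type.
\item[(B)] A corner that is not of type $i$ and had an old chord to a corner of type $i$ has a new chord to a corner of type $i$.
\end{enumerate}
Let $H$ consist of $G_1$ and all new chords, with loops and duplicate edges removed. It is a completion of $G$.

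\emph{Distances.} We show that $\dist_H(u,s)\le\dist_{H_0}(u,s)$ for every source $s$, by induction on the right-hand side. Let $uv$ be the first edge of a geodesic of $H_0$ from $u$ to $s$. If $uv$ is in $G_1$, apply induction to $v$. Otherwise $uv$ is an old chord of a face, and $\dist_{H_0}(u,s)\ge m_s+1$ for the vertex set of that face. In the unipolar case, $u$ is adjacent in $H$ to a vertex that offers $s$. The same holds in the bipolar case when $\dist_{H_0}(u,s)=m_s+1$, by (B), because then $v$ offers $s$ and $u$ does not. When $\dist_{H_0}(u,s)\ge m_s+2$, property (A) gives a vertex offering $s$ within distance two of $u$. In each case, apply induction to the vertex that offers $s$.

\emph{The cover.} Let $X'$ consist of $X$ and the ends of the edges in $F$. By Lemma~\ref{le:corners}, $G_1$ has $\poly(k,d,\tau,|X|)$ corners that are critical for $X'$. Consider an edge of $H$ between $C$ and $V(G)\setminus(C\cup X)$ that has no end in $X'$. It is a new chord, and its ends lie in different components of $G_1-X'$. So each of the two boundary arcs between its ends has a critical corner in its interior. Every new chord either is incident with a center or joins an end of a pocket to a corner of that pocket. The required cover therefore consists of $X'$, the centers of the faces that have a critical corner, and the ends of the pockets that have a critical corner in their interior. This adds at most four vertices per critical corner.
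\end{proof}

\section{Embedding Sketches}\label{se:sketches}

Fix $\Pi\subseteq\{0,\dots,d+1\}^k$, a $\tau$-cohesive graph $G=(V,E)$, and an elimination forest of $G$ of width at most $t$ and branching at most $\tau$.

A \emph{label} is a vector of non-negative integers that is at most some member of $\Pi$. In a multigraph with labeled vertices, a vertex is \emph{satisfied in coordinate $i$} if its label is $0$ in that coordinate or some neighbor has a smaller value there. It is \emph{satisfied} if this holds in all coordinates. A \emph{witness} is a labeled multigraph on $V$ that contains $G$, together with a rotation system, such that all vertices are satisfied and at most one vertex has value $0$ in each coordinate. Its \emph{value} is the number of vertices, minus the number of edges, plus the number of faces.

\begin{property}\label{pr:witness}
Every witness has value at most $2$. The graph $G$ has a $\Pi$-completion if and only if it has a witness of value $2$.
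\end{property}

Indeed, following decreasing labels leads from any vertex to the unique zero of a coordinate. So a witness is connected, and its labels bound the distances to these zeros, which serve as sources. Conversely, an embedded $\Pi$-completion labeled by its profiles is a witness of value $2$.

\begin{definition}
A \emph{partial witness} for a subtree $D$ consists of the following.
\begin{enumerate}
\item A labeled multigraph that contains all edges of $G$ with an end in $D$. Its vertices are those of $D\cup N(D)$ and some anonymous \emph{guests}.
\item A set of \emph{anchors} that includes $N(D)$ and all guests. All non-anchors are satisfied, and at most one non-anchor has value $0$ in each coordinate.
\item A cyclic order of the darts at each non-anchor, and a partition of the darts at each anchor into linearly ordered \emph{blocks}.
\end{enumerate}
\end{definition}

A guest stands for a vertex elsewhere in $G$, whose identity is decided later. The orders define a partial successor map $\sigma$. The orbits of the partial injection $\sigma\circ\alpha$ are cycles, called \emph{closed faces}, and paths. Each path starts with the first dart of a block $b$ and ends with a dart $e$ such that $\alpha(e)$ is the last dart of a block $b'$. We \emph{shortcut} this path to an arc from $b$ to $b'$. These arcs form a permutation of the blocks. The \emph{value} of a partial witness is the number of non-anchors, minus the number of edges, plus the number of closed faces.

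\begin{definition}
The \emph{sketch} of a partial witness for $D$ records:
\begin{itemize}
\item for each anchor, its label, the coordinates in which it is satisfied, and whether it is a guest, a vertex of $D$, or a specified vertex of $N(D)$;
\item the blocks, the anchor of each block, and the arcs;
\item the coordinates in which some non-anchor has value $0$.
\end{itemize}
Blocks, guests and anchors in $D$ are recorded only up to renaming. The \emph{size} of the sketch is the number of anchors plus the number of blocks.
\end{definition}

There are $2^{\poly(B,k,d)}$ sketches of size at most $B$.

Let $H$ be an embedded $\Pi$-completion, labeled by its profiles. Orient the edges of $H$ that are not in $G$ so that all out-degrees are at most $3$, which is possible in every planar graph. Cut the cyclic order at each vertex into a linear order. The \emph{restriction} $H_D$ of $H$ to a subtree $D$ is the following partial witness.
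\begin{itemize}
\item Its edges are the edges of $G$ with an end in $D$ and the oriented edges with tail in $D$. Heads outside $D\cup N(D)$ are guests.
\item Its anchors are the vertices of $N(D)$, the guests, and the vertices of $D$ that are heads of oriented edges with tail outside $D$.
\item A non-anchor has all its darts in $H_D$ and keeps its cyclic order. The blocks at an anchor are the maximal intervals of darts of $H_D$ in its linear order.
\end{itemize}

\begin{lemma}\label{le:small}
There is $B=\poly(k,d,t,\tau)$ such that, if $H$ is given by Lemma~\ref{le:align}, the sketch of every restriction $H_D$ has size at most $B$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{le:align} with $C=D$ and $X=N(D)$, and let $W$ be the resulting cover. Every anchor outside $X$ is the head of an oriented edge with exactly one end in $D$. That edge has an end in $W\cup X$. So the anchor lies in $W$ or is an out-neighbor of a vertex of $W\cup X$. Hence the set $A$ of anchors has size at most $4(|W|+t)$.

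A vertex outside $A$ has either all or none of its edges in $H_D$. So every bridge of $A$ in $H$ lies entirely inside or entirely outside $H_D$. Each block therefore ends at a critical corner or at the cut of its vertex. Lemma~\ref{le:corners} now bounds the number of blocks.
\end{proof}

\section{Algorithmic Framework}\label{se:algorithm}

We keep the setting of Section~\ref{se:sketches} and process the forest bottom-up. The \emph{record} of a subtree stores, for each sketch of size at most $B$, the largest value of a partial witness with that sketch generated so far, if there is one. Let $D=T_v$, and let $D_1,\dots,D_r$ be the subtrees of the children of $v$. We perform the following four operations in all possible ways, and enter each result of size at most $B$ in the record of $D$.

\lead{Addition operation.} Choose one entry from the record of each $D_i$, and choose a \emph{seed}. The vertices of the seed are $v$, the vertices of $N(D)$, and at most three guests. All of them are anchors and have arbitrary labels. Its edges are those of $G$ between $v$ and $N(D)$, and one edge from $v$ to each guest. Every dart of the seed is a block. Take the disjoint union of the chosen parts.

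\lead{Merge operation.} Identify all copies of each vertex of $N(D)\cup\{v\}$, and make any further identifications of anchors. Identified anchors must have equal labels, and two distinct vertices of $G$ must never be identified. A merged anchor is a guest if all its constituents were guests. It keeps all their blocks, and it is satisfied in each coordinate in which one of them was.

\lead{Link operation.} Any number of times, choose two blocks $b,b'$ at the same anchor and append $b'$ to $b$. This joins the path that ends at $b$ to the path that starts at $b'$. If these paths are distinct, their two arcs become one. If they coincide, the arc disappears and a closed face is created.

\lead{Release operation.} Choose any set of satisfied anchors in $D$ that have exactly one block each. Close each of these blocks into a cyclic order, updating the arcs as in a link with $b'=b$, and make these vertices non-anchors. Discard the result if two non-anchors have value $0$ in the same coordinate.

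\medskip
When all roots have been processed, we perform the operations once more, with $D=V$, with the roots as children, and without a seed. We accept if some result has no anchors and has value $2$. To prescribe a vertex as the $i$-th source, we require its label to be $0$ in coordinate $i$ in its own seed.

\begin{lemma}\label{le:dp}
The procedure accepts if and only if $G$ has a $\Pi$-completion, with the prescribed sources if any. It spends $2^{\poly(k,d,t,\tau)}$ time per vertex.
\end{lemma}
\begin{proof}
Applied to partial witnesses for $D_1,\dots,D_r$, the operations produce a partial witness for $D$. Its sketch depends only on the chosen sketches and on the choices made. So does the difference between its value and the sum of the values of the parts. It is therefore enough to store sketches with their best values. A final result without anchors is a witness, so acceptance is correct by Property~\ref{pr:witness}.

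Conversely, let $H$ be given by Lemma~\ref{le:align}. We check that the operations can produce $H_D$ from $H_{D_1},\dots,H_{D_r}$. Use the seed that has one guest for each oriented edge leaving $v$. The edges of the parts then partition the edges of $H_D$. A non-anchor of $H_{D_i}$ occurs in no other part, so we can identify all anchors that represent the same vertex of $H$. Each block of $H_D$ is a concatenation of blocks of the parts. Each vertex that becomes a non-anchor has all its darts present, so it is satisfied, and its blocks can be linked into one and released. In the same way, the final step produces $H$.

By Lemma~\ref{le:small} and induction, the record of each subtree $D$ contains the sketch of $H_D$ with at least the value of $H_D$. The final step thus produces a witness of value at least $2$. By Property~\ref{pr:witness}, its value is exactly $2$.

At each vertex we combine at most $\tau$ sketches of size at most $B$ with one seed, which leaves $2^{\poly(k,d,t,\tau)}$ choices. Values are integers of absolute value $O(n)$.
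\end{proof}

It remains to make the input cohesive.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Reject if $G$ is not planar or has treewidth greater than $t=3d+1$. Otherwise compute a tree-decomposition of width at most $t$ in $2^{\poly(d)}n$ time~\cite{Bod96}, and from it a connected elimination forest of width at most $t$.

We prune the forest bottom-up. At a vertex $v$, consider the subtrees of its children that are pieces of the current graph, and group them by neighborhood and signature. Keep at most $m$ subtrees of each group and delete the others. At the end, do the same for the subtrees of the roots. By Lemma~\ref{le:prune}, no deletion changes the answer. A sibling with the same neighborhood always remains, so all other subtrees stay connected and keep their neighborhoods.

The neighborhood of each child subtree contains $v$ and lies in $N(T_v)\cup\{v\}$. So at most $(t+1)\cdot O(d)\cdot m$ pieces remain at $v$. Since $G$ has no $K_{3,3}$-minor, at most $2(t+1)^3$ child subtrees have three or more neighbors. The pruned forest therefore has branching at most some $\Delta=\poly(d)$. Put $\tau=t+\Delta+2$.

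We explain how to compute the signature of a subtree $D$ at the moment it is needed. Its interior has already been pruned, so $G[D]$ is $(t+\Delta)$-cohesive by Lemma~\ref{le:cohesive}. Hence $G_D$, which has two more vertices, is $\tau$-cohesive. Placing $x$ and $y$ above the root of $D$ gives an elimination forest of $G_D$ of width at most $t$. Lemma~\ref{le:dp}, with $k=2$ and sources $(x,y)$, then decides for each of the $O(d)$ down-closed sets $\Lambda$ whether $\Lambda$ belongs to the signature.

For fixed $\Lambda$, the record of a subtree depends only on that subtree and its incident edges. We therefore compute each such record once, right after pruning at the root of the subtree. Each signature then needs only the steps at $x$ and $y$ and the final step. The whole pruning phase takes $2^{\poly(d)}n$ time.

The pruned graph is $\tau$-cohesive by Lemma~\ref{le:cohesive}. We run the procedure of Lemma~\ref{le:dp} on it for each set $\Pi$ of Lemma~\ref{le:reduce}, and accept if some run accepts. There are $2^{\poly(d)}$ runs, and $k$, $t$ and $\tau$ are polynomial in $d$. The total time is $2^{\poly(d)}n$.
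\end{proof}

\section{Conclusions and Open Problems}\label{se:conclusions}

We have shown that polynomially many hubs certify the diameter of a planar graph, and used this to solve \textsc{Planar Diameter Improvement} in $2^{d^{O(1)}}n$ time. Our polynomials have large degree, and we have not tried to reduce it. What is the true growth of the smallest hub set, and can the running time be brought down to $2^{O(d\log d)}n$?

Lemma~\ref{le:prune} changes the embedding, so our algorithm does not cover prescribed embeddings of graphs that are not $3$-connected. Lemma~\ref{le:align} preserves the embedding and may be a starting point for that variant.

Finally, the proof of Theorem~\ref{th:hubs} relies on Property~\ref{pr:k33}, which fails on other surfaces. Do graphs of bounded genus and diameter at most $d$ also have hub sets of size polynomial in $d$?

\end{document}
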